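\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\delta}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\n}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\f}{\phi}
\newcommand{\1}{\mathbf 1}
\begin{document}

\title{The sharp form of Bourgain's discretization theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
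Let $X$ be an $n$-dimensional normed space and let $Y$ be an infinite dimensional Banach space. Bourgain proved that if $\d\le \exp(-e^{Cn\log n})$, then the bi-Lipschitz distortion of $X$ in $Y$ is at most twice that of any $\d$-net in the unit ball of $X$. We show that $\d\le\exp(-e^{Cn})$ suffices.

We also show that the new bound is optimal up to the value of the universal constant $C$. For every $K>1$ there is $c>0$ such that for all large $n$ one can find $X$ and $Y$ for which the $\exp(-e^{cn})$-nets in the unit ball of $X$ embed into $Y$ with distortion at most $1+1/K$, while every embedding of $X$ into $Y$ has distortion at least $K$.
\end{abstract}

\section{Introduction}

For a metric space $M$ and a Banach space $Y$, let $c_Y(M)$ be the infimum of those $D\ge1$ for which some $f:M\to Y$ satisfies $d_M(x,y)/D\le\|f(x)-f(y)\|_Y\le d_M(x,y)$ for all $x,y\in M$. Let $X$ be a normed space of dimension $n$ with unit ball $B_X$, and assume that $\dim Y=\infty$. Then $c_Y(X)\le\sqrt n$ by the theorems of John and Dvoretzky. By a $\d$-net we mean a maximal $\d$-separated set. Ribe's rigidity theorem~\cite{Rib76} rests on the fact that $c_Y(X)$ can be read off from a sufficiently fine net in $B_X$; see also~\cite{HM82,BL00}. Bourgain's discretization problem asks how fine the net has to be. Following Giladi, Naor and Schechtman~\cite{GNS12}, we measure this as follows.

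\begin{definition}[Discretization modulus]
Given $\e\in(0,1)$, denote by $\d_{X\hookrightarrow Y}(\e)$ the supremum of the set of $\d\in(0,1)$ for which $c_Y(\n)\ge(1-\e)c_Y(X)$ whenever $\n$ is a $\d$-net in $B_X$.
\end{definition}

Bourgain's discretization theorem~\cite{Bou87}, in the form proved in~\cite{GNS12}, is the estimate
\begin{equation}\label{eq:bourgain}
\d_{X\hookrightarrow Y}(\e)\ge \exp\left(-(c_Y(X)/\e)^{Cn}\right)\ge\exp\left(-(n/\e)^{Cn}\right).
\end{equation}
Here and below $C,c>0$ are universal constants whose values may change between occurrences. For fixed $\e$, the bound~\eqref{eq:bourgain} is $\exp(-e^{O(n)})$ when $c_Y(X)$ stays bounded, and $\exp(-e^{O(n\log n)})$ in general. Our first result removes the dependence on the distortion.

\begin{theorem}\label{thm:lower}
There is a universal constant $C$ such that if $\dim X=n$, $\dim Y=\infty$ and $\e\in(0,1)$, then
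\begin{equation}\label{eq:new}
\d_{X\hookrightarrow Y}(\e)\ge \exp\left(-(C/\e)^{n+2}\right).
\end{equation}
\end{theorem}

To the best of our knowledge, \eqref{eq:bourgain} had not been improved for general targets. Other proofs, based on quantitative affine approximation, were found for uniformly convex or UMD targets by Li and Naor~\cite{LN13}, by Hyt\"onen, Li and Naor~\cite{HLN16}, and by Hyt\"onen and Naor~\cite{HN19}. They do not go beyond~\eqref{eq:bourgain}, so Theorem~\ref{thm:lower} is new for the class of uniformly convex targets as well. For special targets much more is true: $\d_{X\hookrightarrow L_p}(\e)\ge c\e^2n^{-5/2}$ by~\cite{GNS12}, and Ostrovskii and Randrianantoanina~\cite{OR18} studied the scope of the method behind this estimate.

In the opposite direction, the upper bounds that we know of in the literature decay only polynomially in $n$. An example is the bound $\d_{\ell_1^n\hookrightarrow L_2}(1/2)\le 8/n$ of~\cite{GNS12}. The question of the true order of magnitude is raised in~\cite{GNS12} and again in~\cite{Nao21}. Our second result shows that doubly exponentially fine nets cannot be avoided, even if the net is assumed to embed almost isometrically and a large loss in the distortion is allowed.

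\begin{theorem}\label{thm:upper}
There is a universal constant $m_0$ with the following property. For all integers $m\ge m_0$ and $n\ge m^{40}$ there are an $n$-dimensional normed space $X$ and a Banach space $Y$, isomorphic to $\ell_1$, such that $c_Y(X)\ge m/7$, and yet every $\d$-separated set $\n\subseteq B_X$ with $\d\ge\exp(-e^{n/m^{33}})$ satisfies $c_Y(\n)\le1+5/m$.
\end{theorem}

Taking $m$ to be a large multiple of $1/(1-\e)$ in Theorem~\ref{thm:upper} and combining this with Theorem~\ref{thm:lower}, we determine the worst case behavior of the discretization modulus.

\begin{corollary}\label{cor:sharp}
For every $\e\in(0,1)$ there are $c_\e,C_\e\in(0,\infty)$ such that for all sufficiently large $n$,
$$
\exp\left(-e^{C_\e n}\right)\le\inf_{\substack{\dim X=n\\ \dim Y=\infty}}\d_{X\hookrightarrow Y}(\e)\le\exp\left(-e^{c_\e n}\right).
$$
\end{corollary}

One may also let $m$ grow. The choice $m=\lfloor n^{1/66}\rfloor$ gives spaces for which the $\exp(-e^{\sqrt n})$-nets in $B_X$ embed into $Y$ with distortion $1+o(1)$, while $c_Y(X)\ge cn^{1/66}$. We did not try to optimize these exponents. We do not know whether the dependence on $\e$ in~\eqref{eq:new} is of the right form as $\e\to0$. Since the targets in Theorem~\ref{thm:upper} are renormings of $\ell_1$ that depend on $n$, the behavior of the modulus for a fixed uniformly convex target also remains open.

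\begin{remark}
The proof of Theorem~\ref{thm:lower} keeps the outline of Bourgain's proof: one almost extends the embedding, smooths it at many scales, and looks for a scale at which the averaged norms of the derivatives stop growing. Lemma~\ref{lem:count} below is a version of his final averaging step. The new ingredient is Lemma~\ref{lem:confine}. Choosing the Euclidean structure for the smoothing by means of asymptotic convex geometry is an idea that also appears in~\cite{HN19}.

In the proof of Theorem~\ref{thm:upper}, the space $X$ is random, in the tradition of Gluskin~\cite{Glu81}. Norms built from subsets of a large almost orthogonal system were used by Pisier~\cite{Pis15} to estimate the entropy of the Banach--Mazur compactum. We also rely on Maurey's empirical method~\cite{Pis81} and on tree embeddings of transportation cost~\cite{Cha02,FRT04}. Lipschitz functions that are flattened on prescribed thin sets are familiar from non-differentiability constructions; see~\cite{ACP10}.
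\end{remark}

\section{The strategy of the proof of Theorem~\ref{thm:lower}}\label{sec:strategy}

Theorem~\ref{thm:lower} is trivial for $n=1$, so let $n\ge2$. We write $B_N$ for the unit ball of a norm $N$ on $\R^n$. A symmetric body is an origin-symmetric compact convex set with nonempty interior.

Let $\Omega$ be a compact metric space with a Borel probability measure $\pi$, and let $k$ be a positive integer. A \emph{word} is an element $v\in\Omega^t$ with $0\le t\le k$, and we put $|v|=t$. Suppose that a norm $N_v$ on $\R^n$ is attached to each word, with $N_v(x)$ continuous in $(v,x)$. For $0\le j\le k-|v|$ define a norm $N_v^j$ by
$$
N_v^j(x)=\int_{\Omega^j}N_{vu}(x)\,d\pi^{\otimes j}(u),
$$
where $vu$ denotes concatenation. We call the family a \emph{submartingale of norms} if $N_v\le N_v^1$ whenever $|v|<k$. In that case $N_v^j$ is nondecreasing in $j$. Theorem~\ref{thm:lower} will follow from the next statement.

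\begin{theorem}\label{thm:sub}
Let $(N_v)_{|v|\le k}$ be a submartingale of norms on $\R^n$. Assume that some norm $\|\cdot\|$ satisfies
\begin{equation}\label{eq:range}
\|\cdot\|\le N_v\le n^2\|\cdot\|\qquad\text{for all words } v.
\end{equation}
If $\e\in(0,1)$ and $k\ge(C/\e)^{n+1}$, then $N_v^1\le(1+\e)N_v$ for some word $v$ with $|v|<k$.
\end{theorem}

Fix a submartingale of norms satisfying~\eqref{eq:range}. A \emph{window} of length $m$ is a pair $W=(v,m)$, where $v$ is a word and $1\le m\le k-|v|$. A \emph{random word of $W$} is obtained by choosing $j\in\{0,\ldots,m-1\}$ uniformly and appending to $v$ a sequence of $j$ independent letters with law $\pi$. We say that $W$ is \emph{$\Lambda$-confined} if there is a symmetric body $\Pi$ such that, with probability at least $1/2$, a random word $w$ of $W$ satisfies
\begin{equation}\label{eq:confined}
B_{N_w}\subseteq\Pi\qquad\text{and}\qquad\vol(\Pi)\le\Lambda\,\vol(B_{N_w}).
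\end{equation}

\begin{lemma}\label{lem:count}
If some window $(v,m)$ with $m>2n^2\Lambda(4/\e)^{n+1}$ is $\Lambda$-confined, then the conclusion of Theorem~\ref{thm:sub} holds.
\end{lemma}

\begin{proof}
By~\eqref{eq:range} we may intersect $\Pi$ with the unit ball of $\|\cdot\|$, after which all our norms are at most $2n^2$ on $2\Pi$. Suppose that the conclusion fails. For $w$ as in~\eqref{eq:confined} choose $a$ with $N_w(a)=1$ and $N_w^1(a)>1+\e$. On the set $a+\frac\e2B_{N_w}\subseteq2\Pi$ we have $N_w\le1+\e/2$, whereas the mean of $N_w^1$ over this set is at least $N_w^1(a)$ by convexity. Since $N_w^1\ge N_w$ everywhere, it follows that $\int_{2\Pi}(N_w^1-N_w)\ge(\e/2)^{n+1}\vol(\Pi)/\Lambda$. The expectation over a random word of the window telescopes, and therefore
$$
\frac{(\e/2)^{n+1}\vol(\Pi)}{2\Lambda}\le\E\int_{2\Pi}(N_w^1-N_w)=\frac1m\int_{2\Pi}(N_v^m-N_v)\le\frac{2^{n+1}n^2\vol(\Pi)}{m}.
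$$
This contradicts the assumption on $m$.
\end{proof}

By~\eqref{eq:range}, every window is $n^{2n}$-confined. Using this in Lemma~\ref{lem:count} gives a bound of the same order as~\eqref{eq:bourgain}. The improvement comes from the following lemma, which is proved in Section~\ref{sec:confine}.

\begin{lemma}\label{lem:confine}
There is a universal constant $C_0$ such that if $k\ge C_0^n$, then some window of length at least $k/C_0^n$ is $C_0^n$-confined.
\end{lemma}

Theorem~\ref{thm:sub} is an immediate consequence of Lemmas~\ref{lem:count} and~\ref{lem:confine}. To apply it we need Bourgain's almost extension theorem~\cite{Bou87,Beg99}, in the following form from~\cite[Lemma~2.1]{GNS12}.

\begin{lemma}\label{lem:ext}
Let $0<\e<1/8$ and $0<\d<\e/(4n)$. Let $\n$ be a $\d$-net in $B_X$ and let $f$ be a $1$-Lipschitz map from $\n$ to a Banach space $Z$. There is a Lipschitz map $F:X\to Z$ which is $(1+\e)$-Lipschitz on $\frac12B_X$ and satisfies $\|F(x)-f(x)\|_Z\le9n\d/\e$ for all $x\in\n$.
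\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix $\e\in(0,1/8)$. Let $k=\lceil(C/\e)^{n+1}\rceil$ with $C$ as in Theorem~\ref{thm:sub}, and put $b=12n^2/\e^2$. We will show that if $\d\le b^{-k-2}$, then every $\d$-net $\n$ in $B_X$ satisfies $c_Y(\n)\ge(1-4\e)c_Y(X)$. Since $\log b\le C^n/\e$, the theorem follows on replacing $\e$ by $\e/8$.

Take any $D$ with $c_Y(\n)<D\le1.1\sqrt n$, and a $1$-Lipschitz $f:\n\to Y$ whose inverse is $D$-Lipschitz. Apply Lemma~\ref{lem:ext} with $Z$ the finite dimensional span of $f(\n)$. Approximating points by elements of $\n$, we get
\begin{equation}\label{eq:Flower}
\forall x,y\in\tfrac14B_X,\qquad\|F(x)-F(y)\|_Y\ge\frac{\|x-y\|_X}{D}-\frac{20n\d}{\e}.
\end{equation}
Let $\Omega=B_X$ with normalized Lebesgue measure $\pi$, and let $U_1,\ldots,U_{k+1}$ be independent with law $\pi$. For $0\le t\le k$ and $v=(u_1,\ldots,u_t)$ define
$$
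F_t(x)=\E F\Big(x+\sum_{j=t+1}^{k+1}b^{-j}U_j\Big),\qquad x_v=\sum_{j=1}^tb^{-j}u_j,\qquad T_v=F_t'(x_v).
$$
Each $F_t$ is continuously differentiable, being the convolution of a Lipschitz map with a compactly supported density. Since $\sum_{j\ge1}b^{-j}<1/8$, we have $\|T_v\|\le1+\e$. Also $T_v=\int T_{vu}\,d\pi(u)$ when $|v|<k$.

Fix $v$ with $|v|=t<k$ and $a\in X$ with $\|a\|_X=1$. Write $r=b^{-t-1}$ and $\ell=\e/n$. On $\frac14B_X$ we have $\|F_{t+1}-F\|_Y\le3r/b$. Hence, by~\eqref{eq:Flower}, every $z\in\frac18B_X$ satisfies
$$
\frac1\ell\int_0^\ell\|F_{t+1}'(z+r\tau a)a\|_Yd\tau\ge\frac{\|F_{t+1}(z+r\ell a)-F_{t+1}(z)\|_Y}{r\ell}\ge\frac1D-\frac{6}{b\ell}-\frac{20n\d}{\e r\ell}\ge\frac{1-\e}{D}.
$$
In the last step we used $\d/r\le b^{-2}$ and $D\le n$. Integrate this over $z=x_v+ru$ with $u\in(1-\ell)B_X$. Since $(1-\ell)B_X+\tau a\subseteq B_X$ for $\tau\in[0,\ell]$, we obtain
\begin{equation}\label{eq:average}
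\int_\Omega\|T_{vu}a\|_Y\,d\pi(u)\ge(1-\ell)^n\,\frac{1-\e}{D}\ge\frac{(1-\e)^2}{D}.
\end{equation}

Set $N_v(x)=\max\{\|x\|_X,2D\|T_vx\|_Y\}$. By convexity this is a submartingale of norms, and~\eqref{eq:range} holds because $2D(1+\e)\le n^2$. Theorem~\ref{thm:sub} and~\eqref{eq:average} provide a word $v$ for which
$$
\forall x\in X,\qquad N_v(x)\ge\frac{N_v^1(x)}{1+\e}\ge\frac{2(1-\e)^2}{1+\e}\|x\|_X.
$$
The last coefficient exceeds $1$, so $N_v(x)=2D\|T_vx\|_Y$ for all $x$. Thus $T_v$ has distortion at most $D(1+\e)^2/(1-\e)^2\le D/(1-4\e)$. It remains to let $D$ decrease to $c_Y(\n)$.
\end{proof}

\section{Proof of Lemma~\ref{lem:confine}}\label{sec:confine}

Since every window is $n^{2n}$-confined, we may assume that $n$ exceeds any given universal constant. The proof is a volume increment argument. Each increment shortens the window by a factor that is only polynomial in $n$, and there will be $o(n/\log n)$ increments. A factor $C^n$ is lost just once, when no further increment is available.

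We use the following classical facts; see~\cite{Pis89}.
\begin{itemize}
\item (Lewis, Figiel--Tomczak-Jaegermann, Pisier.) For every norm $N$ on $\R^n$ there is a scalar product whose standard Gaussian vector $g$ satisfies $\E N(g)=1$ and $\E\sup_{x\in B_N}\langle x,g\rangle\le Cn\log n$.
\item (Sudakov.) A bounded set $K\subseteq\R^n$ can be covered by $\exp(Ct^{-2}(\E\sup_{x\in K}\langle x,g\rangle)^2)$ Euclidean balls of radius $t$.
\item (Pr\'ekopa--Leindler.) If $s\in(0,1)$ and measurable functions $f_0,f_1,h\ge0$ satisfy $h((1-s)x+sy)\ge f_0(x)^{1-s}f_1(y)^s$ for all $x,y$, then $\int h\ge(\int f_0)^{1-s}(\int f_1)^s$.
\end{itemize}
Moreover, for symmetric bodies $K,L$ and $z\in\R^n$ we have
\begin{equation}\label{eq:volumes}
\vol(K\cap(z+L))\le\vol(K\cap L),\qquad\vol(K+L)\vol(K\cap L)\le4^n\vol(K)\vol(L).
\end{equation}
The first inequality follows from the Brunn--Minkowski inequality. For the second, note that $\1_{2K}*\1_{2L}\ge\vol(K\cap L)$ on $K+L$.

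For a window $W=(v,m)$ put $V(W)=\log\vol(B_{N_v^m})$. By~\eqref{eq:range}, the values of $V$ lie in an interval of length $2n\log n$.

Fix for now a \emph{reference window} $W_0=(v_0,m_0)$ and write $N_*=N_{v_0}^{m_0}$. Give $\R^n$ the scalar product that the first fact above associates with $N_*$, and let $|\cdot|$ be the corresponding norm. Define
$$
\rho=n^{1/10},\qquad B=\{x\in B_{N_*}:\ |x|\le n^{3/5}\}.
$$
By Sudakov's inequality, $e^n$ balls of radius $n^{3/5}$ cover $B_{N_*}$. So~\eqref{eq:volumes} gives
\begin{equation}\label{eq:B}
V(W_0)\le\log\vol(B)+n.
\end{equation}
Every $x\in B_{N_*}$ satisfies $\sqrt{2/\pi}|x|=\E|\langle x,g\rangle|\le Cn\log n$, so $B_{N_*}\subseteq n^2B$. Together with~\eqref{eq:range}, this shows that for every word $w$,
\begin{equation}\label{eq:crude}
N_w\le n^2N_*\qquad\text{and}\qquad B_{N_w}\subseteq n^4B.
\end{equation}

Let $\zeta$ be uniformly distributed on $B$ and independent of $g$. Set
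$$
\gamma_w(x)=\E N_w(x+g),\qquad\f_w(x)=\E N_w(x+\zeta+g),\qquad\f_w^j(x)=\E N_w^j(x+\zeta+g).
$$
These functions are even and convex, and by~\eqref{eq:crude} they are at most $n^3$ on $(\rho+3)B$. By Jensen's inequality and the triangle inequality,
\begin{equation}\label{eq:phi}
\f_w(x)\ge N_w(x),\qquad\f_w(x)\ge\f_w(0)\ge\E N_w(\zeta),\qquad|\f_w(x)-\f_w(y)|\le N_w(x-y).
\end{equation}
The same holds for $\f_w^j$ and $N_w^j$. For $W=(v,m)$ define
$$
\Psi(W)=\log\int_{\rho B}e^{-n\f_v^m(x)}dx.
$$
Any norm $N$ satisfies $\int_{\R^n}e^{-nN}=n!\,n^{-n}\vol(B_N)\le\vol(B_N)$. Also $\f_{v_0}^{m_0}\le3$ on $B$. Therefore
\begin{equation}\label{eq:Psi}
\Psi(W)\le V(W)\qquad\text{and}\qquad\Psi(W_0)\ge\log\vol(B)-3n.
\end{equation}

\begin{lemma}\label{lem:step}
There is a universal constant $C_1$ with the following property. Let $W=(v,m)$ be a window with $m\ge C_1^n$ and
\begin{equation}\label{eq:stepass}
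\log\vol(B)-3n\le\Psi(W)\le V(W)\le\log\vol(B)+2n.
\end{equation}
Then either some window $W'$ of length at least $m/n^{10}$ satisfies $\Psi(W')\ge\Psi(W)+\frac12n^{1/5}$, or some window of length at least $m/C_1^n$ is $C_1^n$-confined.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:confine}, assuming Lemma~\ref{lem:step}]
Let $k\ge(eC_1)^n$ and take the window $(\emptyset,k)$ as the first reference window $W_0$. Starting with $W=W_0$, apply Lemma~\ref{lem:step} and replace $W$ by $W'$, for as long as the first alternative occurs and $V(W)\le V(W_0)+n$. By~\eqref{eq:B} and~\eqref{eq:Psi}, condition~\eqref{eq:stepass} holds at each of these steps, and there are at most $10n^{4/5}+1$ of them. When $V(W)>V(W_0)+n$, make $W$ the new reference window and start again.

At most $2\log n+1$ reference windows can occur. So throughout the process the length of the current window is at least
$$
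k\,n^{-10(10n^{4/5}+1)(2\log n+1)}\ge ke^{-n}\ge C_1^n.
$$
The process must therefore end with the second alternative, which gives a $C_1^n$-confined window of length at least $k/(eC_1)^n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Write $\widetilde N=N_v^m$, $\widetilde\f=\f_v^m$ and $\Psi=\Psi(W)$, and let $L=\{x\in\rho B:\widetilde\f(x)\le14\}$. By~\eqref{eq:phi} and~\eqref{eq:stepass},
$$
\int_{\rho B\setminus L}e^{-n\widetilde\f}\le e^{-7n}\int_{\R^n}e^{-n\widetilde N/2}\le e^{-7n}2^ne^{V(W)}\le\tfrac12e^{\Psi}.
$$
Thus $\int_Le^{-n\widetilde\f}\ge\frac12e^\Psi$. In particular $L$ is a symmetric body and $\E\widetilde N(\zeta)\le\widetilde\f(0)\le14$. The body $K=28B_{\widetilde N}$ contains $L$, and by Markov's inequality it contains at least half of the volume of $B$. So~\eqref{eq:volumes} and~\eqref{eq:stepass} give, for a universal constant $C_2$,
\begin{equation}\label{eq:visible}
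\vol(L+3B)\le3^n\vol(K+B)\le2\cdot12^n\vol(K)\le C_2^n\vol(B).
\end{equation}

\smallskip
\emph{Choosing a word.} Put $m_1=\lfloor m/n^9\rfloor$ and $m_2=\lfloor m/C_3^n\rfloor$, where $C_3$ is a large universal constant. We will take $C_1\ge2C_3$, so $m_1\ge m/n^{10}$ and $m_2\ge m/C_1^n\ge1$. Let $p$ be a random word of the window $(v,\lceil m/2\rceil)$. Independently, let $x$ have the law $\mu$ on $L$ whose density is proportional to $e^{-n\widetilde\f}$. Consider the following three events, where in the third one $w$ is a random word of $(p,m_2)$ and the expectation is over $w$ only:
\begin{align}
\f_p(x)&\le\widetilde\f(x)+1/n,\label{eq:a}\\
\f_p^{m_1}(x)-\f_p(x)&\le n^{-6},\label{eq:b}\\
\E_w\sup_{L+2B}|\f_w-\f_p|&\le n^{-5}.\label{eq:c}
\end{align}
For each $x\in L$ we have $\E_p\f_p(x)\le\widetilde\f(x)\le14$. By Markov's inequality, \eqref{eq:a} has probability at least $1/(15n)$.

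If $0\le c_0\le\cdots\le c_m$, $0\le h\le m/2$, and $t$ is uniform on $\{0,\ldots,\lceil m/2\rceil-1\}$, then telescoping gives
\begin{equation}\label{eq:telescope}
\E[c_{t+h}-c_t]\le2hc_m/m.
\end{equation}
Applying this to $c_t=\f_v^t(x)$ and $h=m_1$, we see that~\eqref{eq:b} fails with probability at most $28n^{-3}$.

Next fix $y\in L+3B$. As random letters are appended to $v$, the values $Z_t=\gamma_{vu_1\cdots u_t}(y)$ form a submartingale in $[0,n^3]$. Hence $\E(Z_{t+h}-Z_t)^2\le\E Z_{t+h}^2-\E Z_t^2$. Applying~\eqref{eq:telescope} to $c_t=\E Z_t^2$ gives $\E_{p,w}|\gamma_w(y)-\gamma_p(y)|\le n^3\sqrt{2m_2/m}$. Now $\f_w(z)$ is the mean of $\gamma_w$ over $z+B$. So by~\eqref{eq:visible},
$$
\E_{p,w}\sup_{L+2B}|\f_w-\f_p|\le\frac1{\vol(B)}\int_{L+3B}\E_{p,w}|\gamma_w-\gamma_p|\le C_2^nn^3\sqrt{2m_2/m}\le n^{-7},
$$
provided $C_3$ is large enough. Thus~\eqref{eq:c} fails with probability at most $n^{-2}$.

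Consequently we can fix a word $p$ satisfying~\eqref{eq:c} for which the set $G$ of those $x\in L$ that satisfy~\eqref{eq:a} and~\eqref{eq:b} has $\mu(G)\ge1/(20n)$. For this word,
\begin{equation}\label{eq:G}
\int_Ge^{-n\f_p}\ge\frac{e^{\Psi-1}}{40n}\ge n^{-2}e^\Psi\qquad\text{and}\qquad\f_p(0)\le15.
\end{equation}
We distinguish two cases according to the size of $\Theta=\log\int_{\rho B}e^{-n\f_p}$.

\smallskip
\emph{Case 1: $\Theta\ge\Psi+n^{9/10}$.} The function $u=\f_p^{m_1}-\f_p$ has the form $u(x)=\E f(x+g)$ with $f\ge0$. Since $u(x+h)=\E[f(x+g)e^{\langle h,g\rangle-|h|^2/2}]$, the Cauchy--Schwarz inequality gives
$$
\forall x,h\in\R^n,\qquad u(x+h)^2\le e^{|h|^2}u(x)u(x+2h).
$$
Let $s=n^{-7/10}$, $x\in G$, $y\in\rho B$ and $h=s(y-x)$. Then $|h|\le2$ and $x+2h\in\rho B$. So by~\eqref{eq:b} we have $u(x+h)^2\le e^4n^{-6}n^3\le n^{-2}$. By the convexity of $\f_p$,
$$
\f_p^{m_1}((1-s)x+sy)\le(1-s)\f_p(x)+s\f_p(y)+1/n.
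$$
The Pr\'ekopa--Leindler inequality and~\eqref{eq:G} now show that $W'=(p,m_1)$ satisfies
$$
\Psi(W')\ge(1-s)(\Psi-2\log n)+s\Theta-1\ge\Psi+n^{1/5}-2\log n-1\ge\Psi+\tfrac12n^{1/5}.
$$
This is the first alternative.

\smallskip
\emph{Case 2: $\Theta<\Psi+n^{9/10}$.} We show that $(p,m_2)$ is confined. Put $\tau=n^{-4}$, and call a word $w$ \emph{stable} if $|\f_w-\f_p|\le\tau/2$ on $L+2B$. By~\eqref{eq:c}, a random word of $(p,m_2)$ is stable with probability at least $1-2/n\ge1/2$. Consider the symmetric compact convex set
$$
\Pi=\big\{x\in n^4B:\ \f_p(y\pm\tau x)\le\f_p(y)+2\tau\ \text{ for all }y\in L+B\big\}.
$$
Let $w$ be stable and $x\in B_{N_w}$. Then $\tau x\in B$ by~\eqref{eq:crude}, and $\f_w(y\pm\tau x)\le\f_w(y)+\tau$ by~\eqref{eq:phi}. Hence $x\in\Pi$. Furthermore $\E N_w(\zeta)\le\f_w(0)\le16$, so $32B_{N_w}$ contains at least half of the volume of $B$. Thus every stable $w$ satisfies
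\begin{equation}\label{eq:stable}
B_{N_w}\subseteq\Pi\qquad\text{and}\qquad\vol(B_{N_w}\cap B)\ge64^{-n}\vol(B).
\end{equation}
It remains to prove that $\vol(\Pi)\le C^n\vol(B)$.

Choose an integer multiple $\sigma$ of $\tau$ in $[1/(2\rho),1/\rho]$. Let $y\in G$ and $x\in\Pi\cap\rho B$. The points $(1-\sigma)y+i\tau x$, $0\le i\le\sigma/\tau$, lie in $L+B$. Using the definition of $\Pi$ repeatedly, then convexity and~\eqref{eq:G}, we get
$$
\f_p((1-\sigma)y+\sigma x)\le\f_p((1-\sigma)y)+2\sigma\le(1-\sigma)\f_p(y)+17\sigma.
$$
Since $(1-\sigma)y+\sigma x\in\rho B$, the Pr\'ekopa--Leindler inequality yields
$$
\Theta\ge(1-\sigma)(\Psi-2\log n)+\sigma\big(\log\vol(\Pi\cap\rho B)-17n\big).
$$
By the assumption of Case 2 and~\eqref{eq:stepass}, it follows that
$$
\log\vol(\Pi\cap\rho B)\le\Psi+17n+2\rho(n^{9/10}+2\log n)\le\log\vol(B)+22n.
$$
In view of~\eqref{eq:stable}, we have $\vol(\Pi\cap\rho B)\le(64e^{22})^n\vol(\Pi\cap B)$. The usual volume bound for a maximal separated set then shows that $\Pi\cap\rho B$ is covered by $C_4^n$ translates of $\Pi\cap B$, where $C_4=3\cdot64e^{22}$. For $\lambda\ge1$, the set $\Pi\cap\lambda\rho B\subseteq\lambda(\Pi\cap\rho B)$ is therefore covered by $C_4^n$ translates of $\lambda B$. By~\eqref{eq:volumes},
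$$
\vol(\Pi\cap\lambda\rho B)\le C_4^n\vol(\Pi\cap\lambda B).
$$
Since $\Pi\subseteq\rho^{40}B$, forty applications of this inequality give $\vol(\Pi)\le C_4^{40n}\vol(B)$. By~\eqref{eq:stable}, the second alternative holds with $C_1=\max\{2C_3,64C_4^{40}\}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

The notation of this section is independent of Sections~\ref{sec:strategy} and~\ref{sec:confine}. The norm of $X$ will be a small multiple of the Euclidean norm, raised in a random set of almost orthogonal directions. For each of these directions, the norm of $Y$ will involve test functions that recover it between any two points of a fine net, but that are flat on a thin periodic set of ``holes''. We will show that for every operator from $X$ to $Y$, the holes of some direction are placed so that the operator compresses it.

Fix $m\ge m_0$ and $n\ge m^{40}$, where $m_0\ge100$ is a large universal constant. Put
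$$
k=\big\lfloor e^{n/m^{32}}\big\rfloor,\qquad s=16k^{2m+19},\qquad\mathcal R=\{1,2^{-1},\ldots,2^{-k}\}.
$$
Since $n/m^{32}\ge n^{1/5}$, we have $k\ge n$. Let $|\cdot|$ be the standard Euclidean norm on $\R^n$.

There is a set $A$ of $k^{7m}$ unit vectors with $|\langle a,a'\rangle|\le m^{-15}$ for all distinct $a,a'\in A$. Indeed, by Hoeffding's inequality, independent uniform elements of $\{\pm n^{-1/2}\}^n$ fail to have this property with probability at most $k^{14m}e^{-n/(2m^{30})}<1$. Any signed sum of $q$ distinct elements of $A$ satisfies
\begin{equation}\label{eq:signs}
\Big|\sum\pm a\Big|^2\le q+q^2m^{-15}.
\end{equation}
If $q\ge1$ elements of $A$ satisfy $|\langle a,x\rangle|>m^{-7}|x|$ for the same $x$, then~\eqref{eq:signs} gives $q^2m^{-14}<q+q^2m^{-15}$. Hence
\begin{equation}\label{eq:few}
\forall x\in\R^n,\qquad\#\{a\in A:\ |\langle a,x\rangle|>m^{-7}|x|\}\le2m^{14}.
\end{equation}

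Let $M$ be a Euclidean $2^{-k}$-net in $\{x:|x|\le1/2\}$, so that $|M|\le(1+2^k)^n\le e^{k^2}$. Let $\F$ be the space of signed measures on $M$ of total mass zero. For $\psi:\R^n\to\R$ and $y\in\F$ write $\psi[y]=\int\psi\,dy$. A \emph{molecule} is a measure $(\boldsymbol\delta_u-\boldsymbol\delta_{u'})/|u-u'|$ with $u,u'\in M$ distinct. The transportation cost norm $\|\cdot\|_\F$ is the norm whose unit ball is the convex hull of the molecules.

By~\cite{FRT04}, there is a random weighted tree containing $M$ whose metric dominates that of $M$ and, in expectation, exceeds it by a factor of at most $C\log|M|$. Transportation cost on a tree is a weighted $\ell_1$ norm of the net masses crossing the edges. Averaging over the tree and rescaling, as in~\cite{Cha02}, gives a norm $\|\cdot\|_{\mathsf T}$ on $\F$ such that $(\F,\|\cdot\|_{\mathsf T})$ is isometric to a subspace of $L_1$ and
\begin{equation}\label{eq:tree}
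\|y\|_{\mathsf T}\le\|y\|_\F\le C\log|M|\,\|y\|_{\mathsf T}\le k^3\|y\|_{\mathsf T}.
\end{equation}

We now define the holes. A \emph{label} is a sequence $\lambda=((r_i,c_i))_{i=1}^p$ with $0\le p\le m$, $r_i\in\mathcal R$ and $c_i\in m^{-4}r_i\{0,1,\ldots,m^{11}-1\}$. The set $\Lambda$ of labels has at most $(1+(k+1)m^{11})^m\le k^{2m}$ elements. For $r\in\mathcal R$ let
$$
E_{\lambda,r}=\bigcup_{i:\,r_i\le r}\Big\{t\in\R:\ \mathrm{dist}\big(t,c_i+m^7r_i\Z\big)\le m^{-4}\min\{r,m^7r_i\}\Big\}.
$$
An interval $I$ of length at most $r$ meets at most $2+r/(m^7r_i)$ components of the $i$th set in this union, so it meets that set in measure at most $6m^{-4}r$. Therefore
\begin{equation}\label{eq:thin}
\vol_1(I\cap E_{\lambda,r})\le6m^{-3}r.
\end{equation}
For $v=(a,\lambda)\in A\times\Lambda$, $z\in M$ and $r\in\mathcal R$, define
$$
\chi_{z,r}(x)=\min\Big\{1,\Big(2-\frac{|x-z|}{m^2r}\Big)_+\Big\},\qquad J_{v,z,r}=[\langle a,z\rangle-r,\langle a,z\rangle+r]\setminus E_{\lambda,r},
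$$
$$
\f_{v,z,r}(x)=\chi_{z,r}(x)\int_{\langle a,z\rangle}^{\langle a,x\rangle}\1_{J_{v,z,r}}(t)\,dt.
$$
We call the $\f_{v,z,r}$ \emph{test functions}. The integral is at most $r$ in absolute value and $\chi_{z,r}$ is $1/(m^2r)$-Lipschitz, so
\begin{equation}\label{eq:testlip}
|\f_{v,z,r}(x)-\f_{v,z,r}(x')|\le|\langle a,x-x'\rangle|+m^{-2}|x-x'|.
\end{equation}

Let $\G$ be the family consisting of the following $1$-Lipschitz functions on $(\R^n,|\cdot|)$:
\begin{itemize}
\item the functions $x\mapsto|x-z|$ and $m^2r\chi_{z,r}$, for $z\in M$ and $r\in\mathcal R$;
\item all those functions $\frac12\sum_{i=1}^p\pm\f_i$, with $p\le m$ and $\f_1,\ldots,\f_p$ test functions, that are $1$-Lipschitz.
\end{itemize}
By~\eqref{eq:testlip}, $\frac12\f\in\G$ for every test function $\f$. There are at most $e^{2k^2}$ test functions, so $|\G|\le e^{k^3}$.

Let $e_1,\ldots,e_n$ be the standard basis of $\R^n$. Denote by $\mathcal S$ the set of linear maps $S:\R^n\to\F$ such that each $Se_j$ is $k^4$ times an average of $k^{14}$ molecules, with repetitions allowed. Then $|\mathcal S|\le|M|^{2nk^{14}}\le e^{k^{18}}$. For $S\in\mathcal S$, the union $P_S$ of the supports of the measures $Se_j$ has at most $2k^{15}$ points.

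\begin{lemma}\label{lem:maurey}
Let $T_0:\R^n\to\F$ be linear, with $\|T_0e_j\|_\F\le k^4$ for all $j$. Then there is $S\in\mathcal S$ such that $|\psi[Sx-T_0x]|\le|x|/m$ for all $\psi\in\G$ and $x\in\R^n$.
\end{lemma}

\begin{proof}
Write $k^{-4}T_0e_j$ as the expectation of a random molecule, and let $Se_j$ be $k^4$ times the average of $k^{14}$ independent copies of it. For each $\psi\in\G$, Hoeffding's inequality shows that $|\psi[Se_j-T_0e_j]|>1/k$ with probability at most $2e^{-k^4/2}$. So for some outcome this happens for no $\psi$ and no $j$. The lemma follows because $\sqrt n/k\le1/m$.
\end{proof}

Given $S\in\mathcal S$, call $a\in A$ \emph{$S$-regular} if
\begin{equation}\label{eq:reg1}
\forall u,u'\in P_S,\qquad|\langle a,u-u'\rangle|\le m^{-7}|u-u'|,
\end{equation}
and
\begin{equation}\label{eq:reg2}
\forall\psi\in\G,\qquad|\psi[Sa]|\le2.
\end{equation}
By~\eqref{eq:few}, at most $k^{32}$ elements of $A$ violate~\eqref{eq:reg1}. For $v\in A\times\Lambda$ put
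$$
\Gamma_S(v)=\Big\{a\in A:\ \max_{z\in M,\,r\in\mathcal R}\big|\f_{v,z,r}[Sa]\big|>5/m\Big\}.
$$
The next lemma is the main step of the proof.

\begin{lemma}\label{lem:holes}
If $a$ is $S$-regular, then there is $\lambda\in\Lambda$ such that $a\notin\Gamma_S((a,\lambda))$.
\end{lemma}

\begin{proof}
Write $y=Sa$ and $P=P_S$, and assume that there is no such label. Starting from the empty label $\lambda_0$, we construct labels $\lambda_1,\ldots,\lambda_m$. Given $\lambda_{i-1}$, choose $(z_i,r_i)$, with $r_i$ as small as possible, so that $\f_i=\f_{(a,\lambda_{i-1}),z_i,r_i}$ satisfies $|\f_i[y]|>5/m$. Write $\chi_i$ and $J_i$ for the cutoff and the set that define $\f_i$. Since $y$ is supported on $P$, there is $u_i\in P$ with $\chi_i(u_i)\ne0$. Choose $c_i\in m^{-4}r_i\{0,\ldots,m^{11}-1\}$ and $t_i\in c_i+m^7r_i\Z$ with
$$
|t_i-\langle a,u_i\rangle|\le\tfrac12m^{-4}r_i,
$$
and let $\lambda_i$ be $\lambda_{i-1}$ followed by $(r_i,c_i)$. Appending this pair does not change the test functions with $r<r_i$. Hence $r_1\le r_2\le\cdots\le r_m$.

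We claim that the sets $U_i=\{x:\chi_i(x)\ne0,\ \langle a,x\rangle\in J_i\}$ are pairwise disjoint. Let $i<l$, and write $E=E_{\lambda_{l-1},r_l}$.

If $r_l\ge m^7r_i$, then $E\supseteq[t_i-m^3r_i,t_i+m^3r_i]$. This interval contains $J_i$, because $|z_i-u_i|\le2m^2r_i$. So $J_i\cap J_l=\emptyset$, and hence $U_i\cap U_l=\emptyset$.

If $r_l<m^7r_i$, then $E$ contains the interval $I=[t_i-m^{-4}r_l,t_i+m^{-4}r_l]$. Suppose that $\chi_i$ and $\chi_l$ are both nonzero at some point. Then every $u\in P$ with $\chi_l(u)\ne0$ satisfies $|u-u_i|\le8m^2r_l$, and so by~\eqref{eq:reg1},
$$
|\langle a,u\rangle-t_i|\le8m^{-5}r_l+\tfrac12m^{-4}r_i\le m^{-4}r_l.
$$
Since $I\cap J_l=\emptyset$, the integral in the definition of $\f_l$ takes the same value $\beta$ at all such $u$, and $|\beta|\le r_l$. Thus $\f_l=\beta\chi_l$ on $P$. Applying~\eqref{eq:reg2} to $m^2r_l\chi_l$ gives $|\f_l[y]|\le2m^{-2}$, contrary to the choice of $\f_l$. This proves the claim.

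Almost everywhere we have $|\nabla\f_i|\le\1_{U_i}+m^{-2}$. By the claim, $\sum_{i=1}^m|\nabla\f_i|\le2$ almost everywhere. So $\psi=\frac12\sum_{i=1}^m\mathrm{sign}(\f_i[y])\f_i$ belongs to $\G$. But $\psi[y]>5/2$, which contradicts~\eqref{eq:reg2}.
\end{proof}

The number of labels is only a power of $k$. This allows us to assign labels to directions at random, in a way that works for all $S$ at once.

\begin{lemma}\label{lem:random}
There are $v_i=(a_i,\lambda_i)\in A\times\Lambda$, $1\le i\le s$, with $a_1,\ldots,a_s$ distinct and with the following property. Let $S\in\mathcal S$ be such that at least half of the elements of $A$ are $S$-regular, and $|\Gamma_S(v_l)|\le s$ for all $l\le s$. Then there are at least $m^2$ indices $i$ for which $a_i$ is $S$-regular and $a_i\notin\bigcup_{l=1}^s\Gamma_S(v_l)$.
\end{lemma}

\begin{proof}
Choose $v_1,\ldots,v_s$ independently and uniformly from $A\times\Lambda$. Fix $S\in\mathcal S$ for which at least half of $A$ is $S$-regular. By Lemma~\ref{lem:holes}, the event that $a_i$ is $S$-regular and $a_i\notin\Gamma_S(v_i)$ has probability at least $1/(2k^{2m})$. These events are independent, and the expected number of them that occur is at least $8k^{19}$. By Chernoff's inequality, at least $4k^{19}$ of them occur, except with probability $e^{-k^{19}}$.

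Set $\Gamma^*(v)=\Gamma_S(v)$ if $|\Gamma_S(v)|\le s$, and $\Gamma^*(v)=\emptyset$ otherwise. Conditioned on $v_1,\ldots,v_{i-1}$, the event $a_i\in\bigcup_{l<i}\Gamma^*(v_l)$ has probability at most $s^2/|A|$. Hence the probability that it occurs for at least $k^{19}$ indices $i$ is at most
$$
\binom{s}{k^{19}}\Big(\frac{s^2}{|A|}\Big)^{k^{19}}\le\Big(\frac{s^3}{|A|}\Big)^{k^{19}}=\big(16^3k^{57-m}\big)^{k^{19}}\le e^{-k^{19}}.
$$
By symmetry, the same bound holds with $l>i$ in place of $l<i$. Outside these three exceptional events there are at least $2k^{19}\ge m^2$ indices $i$ for which $a_i$ is $S$-regular and $a_i\notin\bigcup_{l\le s}\Gamma^*(v_l)$. The probability that an exceptional event occurs for some $S$, or that two of the $a_i$ coincide, is at most $3e^{k^{18}-k^{19}}+s^2/|A|<1$.
\end{proof}

Fix $v_1,\ldots,v_s$ as in Lemma~\ref{lem:random}. Let $X$ be $\R^n$ with the norm
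$$
\|x\|_X=\max\Big\{\frac{|x|}{m},\ \max_{i\le s}|\langle a_i,x\rangle|\Big\},
$$
and let $Y$ be $\F\oplus\ell_1$ with the norm
\begin{equation}\label{eq:Y}
\|(y,y')\|_Y=\max\Big\{\frac{\|y\|_{\mathsf T}+\|y'\|_{\ell_1}}{m},\ \ \max_{\psi\in\G}\frac{|\psi[y]|}{m},\ \ \max_{i\le s,\,z\in M,\,r\in\mathcal R}\big|\f_{v_i,z,r}[y]\big|\Big\}.
\end{equation}
Since $\F$ is finite dimensional, $Y$ is isomorphic to $\ell_1$.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We first embed the nets. Fix $x_0\in M$ and define $f:M\to Y$ by $f(x)=(\boldsymbol\delta_x-\boldsymbol\delta_{x_0},0)$. Let $x,x'\in M$ be distinct. By~\eqref{eq:tree} and~\eqref{eq:testlip},
$$
\|f(x)-f(x')\|_Y\le(1+1/m)\|x-x'\|_X.
$$
Since $\G$ contains the distance function from $x$, we have $\|f(x)-f(x')\|_Y\ge|x-x'|/m$. Choose $r\in\mathcal R$ with $|x-x'|\le r<2|x-x'|$. Then $\chi_{x,r}(x')=1$ and $r\le2m\|x-x'\|_X$. So by~\eqref{eq:thin}, for every $i\le s$,
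$$
|\f_{v_i,x,r}(x')-\f_{v_i,x,r}(x)|\ge|\langle a_i,x-x'\rangle|-6m^{-3}r\ge|\langle a_i,x-x'\rangle|-\frac{\|x-x'\|_X}{m}.
$$
Hence $\|f(x)-f(x')\|_Y\ge(1-1/m)\|x-x'\|_X$.

Now let $\n\subseteq B_X$ be $\d$-separated, where $\d\ge\exp(-e^{n/m^{33}})\ge4m^22^{-k}$. For $x\in\n$ we have $|x|\le m$, so there is $\widehat x\in M$ with $|\widehat x-x/(2m)|\le2^{-k}$. Since $\|\cdot\|_X\le|\cdot|$, for distinct $x,x'\in\n$ the ratio $2m\|\widehat x-\widehat x'\|_X/\|x-x'\|_X$ differs from $1$ by at most $4m2^{-k}/\d\le1/m$. Thus $x\mapsto f(\widehat x)$ has distortion at most $(m+1)^2/(m-1)^2\le1+5/m$.

It remains to show that $c_Y(X)\ge m/7$. The space $Y$ has the Radon--Nikod\'ym property, so a bi-Lipschitz embedding of $X$ into $Y$ has a point of differentiability~\cite{BL00}. The derivative at such a point is a linear embedding whose distortion is no larger. Since $\|a_i\|_X=1$, it therefore suffices to show that every linear $T:X\to Y$ with $\|T\|\le1$ satisfies $\|Ta_i\|_Y\le7/m$ for some $i$.

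Write $Tx=(T_0x,T_1x)$. By~\eqref{eq:tree} and~\eqref{eq:Y} we have $\|T_0e_j\|_\F\le k^3m\le k^4$. Let $S\in\mathcal S$ be given by Lemma~\ref{lem:maurey}. For all $a\in A$, all $\psi\in\G$ and all test functions $\f$,
\begin{equation}\label{eq:close}
|\psi[Sa-T_0a]|\le1/m\qquad\text{and}\qquad|\f[Sa-T_0a]|\le2/m.
\end{equation}
If $a\in A\setminus\{a_1,\ldots,a_s\}$, then $\|Ta\|_Y\le\|a\|_X=1/m$. For such $a$, \eqref{eq:Y} and~\eqref{eq:close} show that~\eqref{eq:reg2} holds, and that $|\f_{v_l,z,r}[Sa]|\le3/m$ for all $l,z,r$. This has two consequences. First, at most $s+k^{32}\le|A|/2$ elements of $A$ fail to be $S$-regular. Second, $\Gamma_S(v_l)\subseteq\{a_1,\ldots,a_s\}$ for every $l$.

So Lemma~\ref{lem:random} applies to $S$. Let $I$ be a set of $m^2$ indices as in its conclusion. By~\eqref{eq:reg2} and~\eqref{eq:close}, for every $i\in I$ the second term in~\eqref{eq:Y}, evaluated at $Ta_i$, is at most $3/m$. By the definition of $\Gamma_S$ and~\eqref{eq:close}, the third term is at most $7/m$.

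To bound the first term, write $\|(y,y')\|_1=\|y\|_{\mathsf T}+\|y'\|_{\ell_1}$. With this norm $Y$ is isometric to a subspace of $L_1$. By~\eqref{eq:signs} and the almost orthogonality of $A$, we have $\|\sum_{i\in I}\xi_ia_i\|_X\le2$ for all signs $\xi_i$. Choose the signs uniformly at random. The inequalities of Khintchine and Minkowski give
$$
2m\ge\E\Big\|\sum_{i\in I}\xi_iTa_i\Big\|_1\ge\frac1{\sqrt2}\Big(\sum_{i\in I}\|Ta_i\|_1^2\Big)^{1/2}\ge\frac m{\sqrt2}\min_{i\in I}\|Ta_i\|_1.
$$
Hence $\|Ta_i\|_1\le3$ for some $i\in I$. For this index $\|Ta_i\|_Y\le7/m$, as required.
\end{proof}

\end{document}
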